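# Sharp Chern–Simons Inequalities on Spheres and the Hopf Fibration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best constant in the conformally invariant Sobolev inequality for every abelian Chern–Simons functional built from $N\ge2$ closed forms of a common degree $k\ge 2$ on the sphere $S^{kN-1}$. The constant is given by a finite dimensional maximum. Up to conformal transformations, the smooth extremals are restrictions of constant forms. The proof reduces the Euler–Lagrange system to an inequality for a single scalar function.

In particular, we obtain the sharp bound for $\int A\wedge(dA)^n$ on $S^{2n+1}$ for every $n$. It was previously known only for odd $n$.

We then answer the cases $p=1$ and $p=n$ of a question of M. Zhang. The Hopf fibration $S^{2n+1}\to\mathbb{CP}^n$ minimizes the Kähler $1$-energy in its homotopy class for every $n$. For $n\ge2$, the infimum of the Kähler $n$-energy in that class is zero.

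## 1. Introduction

Integrals of the form $\int A\wedge dA\wedge\dots\wedge dA$ have appeared many times in geometry and physics. Whitehead [W47] used the simplest one to express the Hopf invariant. In fluid mechanics the same integral is the helicity, which measures the linking of vortex lines [M69]. The higher powers are the abelian case of the invariants of Chern and Simons [CS74], and a cubic one, with $A$ a $3$-form, is part of the action of eleven dimensional supergravity [CJS78].

These integrals do not depend on a metric. If $dA$ has degree $k$ and the dimension is $m$, they are controlled by the conformally invariant energy $\int|dA|^{m/k}$. In dimension three this control was studied by Freedman and He [FH91]. The problem of the best constant goes back at least to the work of Rivière on the Hopf map [R98]. For the quadratic functional $\int A\wedge dA$ in dimensions $m\equiv3 \pmod 4$, it was recently solved by Wang and Zhang [WZ26b].

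M. Zhang [Z26] then considered the conformally invariant Kähler energies
$$\mathcal E_p(u)=\int_{S^{2n+1}}|u^*\omega^p|^{\frac{2n+1}{2p}}\,dV,\qquad u:S^{2n+1}\to\mathbb{CP}^n,\quad 1\le p\le n,$$
and asked whether the Hopf fibration minimizes them in its homotopy class. He proved that it does when $n$ is odd and $p\le (n+1)/2$, by applying [WZ26b] to $A\wedge(dA)^{(n-1)/2}$, where $dA=u^*\omega$. His argument gives the sharp bound for $\int A\wedge (dA)^n$ when $n$ is odd.

For even $n$, beginning with $S^5$, this substitution is not available. Nor can the sharp constant be obtained from Hölder's inequality and the linear Sobolev inequality for $1$-forms considered in [FL22], since the Hopf form is not optimal for the latter [WZ26a].

Here we solve the best constant problem in all dimensions and for forms of any common degree. Let $m+1=kN$, and let $W$ be a linear combination of wedge products of $N$ components of a vector valued $k$-form. Let $\gamma$ be the maximum of $|W(\Omega)|$ over constant forms $\Omega$ of norm one on $\mathbb R^{m+1}$. We prove that the Chern–Simons functional of $W$ satisfies
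$$|\mathrm{CS}(F)|\le\gamma\Big(\frac N{N-1}\Big)^{N/2}|B^{m+1}|\,\Big(\frac1{|S^m|}\int_{S^m}|F|^{m/k}\,dV\Big)^{\frac{m+1}m}\tag{1.1}$$
for every closed $k$-form $F$, and that the constant is attained. The inequality of [WZ26b] is contained in the case $N=2$, and we do not use it.

The paper is organized as follows. Section 2 defines the functional and studies it on constant forms. Section 3 transfers to the sphere a Gagliardo–Nirenberg inequality of Del Pino and Dolbeault [DD02].

Section 4 contains the main step. To a solution $F$ of the Euler–Lagrange system with multiplier $\kappa$ we associate the scalar function $\rho=|F|^{1/k}$, and we show that
$$\int\big(\rho^{m-1}+\rho^{m-3}|d\rho|^2\big)\le\kappa^2\int\rho^{m+1}.$$
The inequality of Section 3 compares the same two integrals in the opposite direction, and this bounds $\kappa$ from below.

This step has several antecedents. Combining a Bochner formula with a conformal change of metric or a sharp scalar inequality is an idea found in the work of Hijazi [H86], Gursky [G98], and Frank and Loss [FL26]. The splitting of $\nabla F$ is a conformal version of that of Gallot and Meyer [GM75]. Our weight plays the role of the one in Obata's argument [O71].

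In Section 5 we regularize the variational problem, so that no existence or regularity theory is needed at the critical exponent. In Section 6 we prove (1.1) and find its smooth extremals, see Theorems 6.1 and 6.2.

Section 7 answers Zhang's question affirmatively for $p=1$ and negatively for $p=n\ge2$. Together with [Z26], this answers it completely for $n\le3$. We do not decide the intermediate values $1<p<n$ that are not covered by [Z26].

## 2. Preliminaries

### 2.1. Differential Forms on the Sphere

We fix integers $k,N\ge2$ and $r\ge1$, and put
$$m=kN-1,\qquad l=m+1-k=k(N-1),\qquad q=m/k.$$
Thus $m\ge3$, $2\le k\le m-1$ and $m-2k\ge-1$.

The unit sphere $S^m$ is oriented as the boundary of the unit ball $B^{m+1}$. Its metric is $g$, its volume form is $dV$, and $i:S^m\to\mathbb R^{m+1}$ is the inclusion. Unless another measure is displayed, integrals of functions and the norms $\|\cdot\|_t$ refer to the probability measure $dV/|S^m|$.

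Forms take values in $\mathbb R^r$. If $e^1,\dots,e^m$ is an orthonormal coframe, its increasing wedge products are orthonormal. We write $\iota_v$ for the adjoint of $v\wedge{}$, and $\iota_j=\iota_{e^j}$. Then $d=\sum e^j\wedge\nabla_j$ and $d^*=-\sum\iota_j\nabla_j$. To a $k$-form $F$ we always associate the function
$$\rho=|F|^{1/k}.$$
The integral $\int\rho^m=\int|F|^q$ is invariant under conformal transformations.

We shall use four standard facts.

i) For $1<t<\infty$, every closed $k$-form $F\in L^t$ has a primitive $A=d^*\Delta^{-1}F$ with $\|A\|_{W^{1,t}}\le C\|F\|_t$, see [S95]. In particular, smooth closed forms are dense among the closed forms in $L^t$.

ii) If closed forms $F^{(j)}$ converge weakly to $F$ in $L^t$, with $t>N-1$, then each wedge product of $N-1$ of their components converges weakly in $L^{t/(N-1)}$ to the corresponding product for $F$, see [RRT87].

iii) If $F,G\in W^{1,2}$ are $k$-forms and $dF=0$, the Weitzenböck formula gives
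$$\int\Big(\langle\nabla F,\nabla G\rangle+k(m-k)\langle F,G\rangle-\langle d^*F,d^*G\rangle\Big)=0.\tag{2.1}$$

iv) The least eigenvalue of the Hodge Laplacian on closed $k$-forms is $kl$. Its eigenspace consists of the forms $i^*\Omega$ with $\Omega$ constant, see [GM75, IT78].

### 2.2. The Functional CS

Let
$$W(F)=\sum c_{a_1\dots a_N}\,F_{a_1}\wedge\dots\wedge F_{a_N}$$
with real coefficients. We may assume that they are symmetric if $k$ is even and alternating if $k$ is odd. For a constant $k$-form $\Omega$ on $\mathbb R^{m+1}$ we write $W(\Omega)=w(\Omega)\,dx$, and we set
$$\gamma=\max_{|\Omega|=1}|w(\Omega)|.$$
We assume $\gamma>0$, since otherwise there is nothing to prove. We call $\Omega\ne0$ *maximal* if $|w(\Omega)|=\gamma|\Omega|^N$.

**Definition 2.1.** For a closed $k$-form $F=dA$ on $S^m$ we put
$$\mathrm{CS}(F)=\sum c_{a_1\dots a_N}\int_{S^m}A_{a_1}\wedge F_{a_2}\wedge\dots\wedge F_{a_N}.$$
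We also define a $(k-1)$-form $S(F)$, pointwise, by
$$\langle S(F),\xi\rangle\,dV=N\sum c_{a_1\dots a_N}\,\xi_{a_1}\wedge F_{a_2}\wedge\dots\wedge F_{a_N}.$$

If $F\in L^q$, then $A\in W^{1,q}\subset L^{m/(k-1)}$ and $S(F)\in L^{m/l}$. These two exponents are conjugate. Hence CS is a continuous homogeneous polynomial of degree $N$ on the closed forms in $L^q$.

By Stokes' theorem, CS does not depend on the primitive, and
$$\mathrm{CS}(i^*\Omega)=|B^{m+1}|\,w(\Omega),\qquad \frac d{dt}\Big|_{t=0}\mathrm{CS}(F+t\,d\xi)=\int\langle S(F),\xi\rangle\,dV.\tag{2.2}$$
Pulling back a smooth $F$ by a smooth map $S^m\to S^m$ multiplies $\mathrm{CS}(F)$ by the degree of the map.

### 2.3. The Map $S$ and the Constant Forms

Both sides of (1.1) scale in the same way with $W$. From here to the end of Subsection 6.2 we therefore normalize $W$ by
$$\gamma\Big(\frac N{N-1}\Big)^{N/2}=k.$$
Since $k|B^{m+1}|=|S^m|/N$, inequality (1.1) becomes
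$$|L(F)|\le\|\rho\|_m^{m+1},\qquad\text{where}\quad L(F)=\frac{N\,\mathrm{CS}(F)}{|S^m|}=\int\langle S(F),A\rangle.\tag{2.3}$$

**Lemma 2.2.** *At every point, every $k$-form $F$ and every real $1$-form $v$ satisfy*
$$|S(F)|\le\sqrt{kl}\,\rho^{\,l},\qquad \langle S(F),\iota_vF\rangle=0.$$

*Proof.* The form $W(F)$ has degree $m+1$, so it vanishes on the tangent space. Hence $\langle S(F),\iota_vF\rangle\,dV=\iota_vW(F)=0$.

Let $e^0$ be the outward conormal. For tangential $F$ and $\xi$, expanding the product gives
$$w(F+e^0\wedge\xi)=\langle S(F),\xi\rangle.\tag{2.4}$$
Therefore $t\,|S(F)|\le\gamma(|F|^2+t^2)^{N/2}$ for every $t\ge0$. Taking $t=|F|/\sqrt{N-1}$, we obtain $|S(F)|\le k\sqrt{N-1}\,|F|^{N-1}=\sqrt{kl}\,\rho^{\,l}$. ∎

**Proposition 2.3.** *If $\Omega$ is maximal, then $F=i^*\Omega$ has constant norm and gives equality in (2.3).*

*Proof.* At a point of the sphere write $\Omega=F+e^0\wedge\xi$. By (2.4), Lemma 2.2 and the inequality between the arithmetic and geometric means,
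$$\gamma|\Omega|^N=|w(\Omega)|\le k\sqrt{N-1}\,|F|^{N-1}|\xi|\le\gamma\big(|F|^2+|\xi|^2\big)^{N/2}=\gamma|\Omega|^N.$$
Equality in the last inequality forces $|F|^2=(N-1)|\xi|^2$. Thus $|F|^2=\frac{N-1}N|\Omega|^2$ at every point, and (2.2) gives equality in (1.1). ∎

## 3. The Scalar Inequality

In this section we obtain the inequality that will be applied to $\rho$. For $\rho\ge0$ with $\varphi=\rho^{(m-1)/2}\in W^{1,2}(S^m)$, put
$$Q(\rho)=\int\Big(\varphi^2+\frac4{(m-1)^2}|d\varphi|^2\Big).$$
Where $\rho>0$, the integrand is $\rho^{m-1}+\rho^{m-3}|d\rho|^2$.

We need Theorem 1 of [DD02] for the exponent $(m+1)/(m-1)$. It states that every $f\in L^{2m/(m-1)}\cap L^{2(m+1)/(m-1)}(\mathbb R^m)$ with $\nabla f\in L^2$ satisfies
$$\int_{\mathbb R^m}|f|^{\frac{2(m+1)}{m-1}}dy\le C_m\Big(\int_{\mathbb R^m}|f|^{\frac{2m}{m-1}}dy\Big)^{2/m}\int_{\mathbb R^m}|\nabla f|^2dy.\tag{3.1}$$
With the best constant $C_m$, equality holds exactly for the multiples of $(b^2+|y-y_0|^2)^{-(m-1)/2}$, where $b>0$ and $y_0\in\mathbb R^m$.

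**Proposition 3.1.** *For $\rho$ as above,*
$$\int\rho^{m+1}\le\|\rho\|_m^2\,Q(\rho).\tag{3.2}$$
*If equality holds and $\|\rho\|_m=1$, then $\rho^2g=\Psi^*g$ for an orientation preserving conformal transformation $\Psi$.*

*Proof.* Fix $e\in S^m$ and let $y$ be the stereographic coordinate with $y(e)=0$. Then $g=J^2dy^2$, where
$$J=\frac2{1+|y|^2}=1+x\cdot e,\qquad |dJ|_g^2=J(2-J).$$
Put $f=\varphi J^{(m-1)/2}$ and $c=2/(m-1)$. We have
$$f^{\frac{2(m+1)}{m-1}}dy=J\rho^{m+1}dV,\qquad f^{\frac{2m}{m-1}}dy=\rho^m dV,$$
$$c^2|\nabla f|^2dy=\Big(c^2J|d\varphi|^2+2c\,\varphi\langle d\varphi,dJ\rangle+(2-J)\varphi^2\Big)dV.$$
All three are integrable, by the Sobolev embedding on $S^m$.

The choice $\rho=1$ gives equality in (3.1), and this determines $C_m$. Since $\int J=1$, inequality (3.1) reads
$$\int J\rho^{m+1}\le\|\rho\|_m^2\int\Big(c^2J|d\varphi|^2+2c\,\varphi\langle d\varphi,dJ\rangle+(2-J)\varphi^2\Big).$$
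Replacing $e$ by $-e$ replaces $J$ by $2-J$. The average of the two inequalities is (3.2).

Equality in (3.2) implies equality in (3.1). Then $\rho J$ is a multiple of $(b^2+|y-y_0|^2)^{-1}$. So $\rho^2g$ is a constant multiple of the pullback of $g$ by $y\mapsto(y-y_0)/b$, and the constant is $1$ if $\|\rho\|_m=1$. ∎

## 4. Reduction to the Function $\rho$

The critical points of our problem satisfy the coupled system
$$dF=0,\qquad d^*(\rho^{m-2k}F)=\kappa\,S(F).$$
In this section we deduce from it, and from a perturbation of it, an inequality that involves only $\rho$.

### 4.1. The Auxiliary Tensor $M$

This subsection is purely algebraic. At one point, let $F$ be a $k$-form, $v=\sum v_je^j$ a real $1$-form, and $Z$ a $(k-1)$-form with $\langle Z,\iota_jF\rangle=0$ for every $j$. We say that a family $T=(T_1,\dots,T_m)$ of $k$-forms is *of type* $a\in\mathbb R$ if
$$\sum_je^j\wedge T_j=0,\qquad-\sum_j\iota_jT_j=Z+a\,\iota_vF,\qquad\langle T_j,F\rangle=k\,v_j|F|^2.\tag{4.1}$$
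We put $a_0=m-2k$ and define
$$M_j=(k+1)v_jF-\iota_j(v\wedge F)-e^j\wedge\Big(\iota_vF+\frac1lZ\Big).\tag{4.2}$$

**Lemma 4.1.** *If $T$ is of type $a$, then*
$$|T|^2=|T-M|^2+k(k+1)|v|^2|F|^2+(2a-a_0)|\iota_vF|^2+\frac1l|Z|^2.$$

*Proof.* We pair $T$ with the three terms of (4.2). By (4.1) and the orthogonality of $Z$ and $\iota_vF$,
$$\begin{aligned}\langle T,M\rangle&=k(k+1)|v|^2|F|^2+\Big\langle Z+a\,\iota_vF,\ \iota_vF+\frac1lZ\Big\rangle\\&=k(k+1)|v|^2|F|^2+a|\iota_vF|^2+\frac1l|Z|^2.\end{aligned}\tag{4.3}$$

Next we check that $M$ is of type $a_0$. The operator $\sum e^j\wedge\iota_j$ is multiplication by $k+1$ on $(k+1)$-forms, so $\sum e^j\wedge M_j=0$. The operator $\sum\iota_j(e^j\wedge\cdot)$ is multiplication by $l$ on $(k-1)$-forms, so
$$-\sum_j\iota_jM_j=Z+(l-k-1)\iota_vF=Z+a_0\,\iota_vF.$$
Finally,
$$\langle M_j,F\rangle=(k+1)v_j|F|^2-\langle v\wedge F,e^j\wedge F\rangle-\langle\iota_vF,\iota_jF\rangle=k\,v_j|F|^2.$$

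Hence $|M|^2$ is given by (4.3) with $a_0$ in place of $a$. The lemma follows from $|T|^2=|T-M|^2+2\langle T,M\rangle-|M|^2$. ∎

### 4.2. The Integral Estimate

**Proposition 4.2.** *Let $\delta>0$, $\varepsilon\ge0$, $\kappa\in\mathbb R$ and $\theta(\rho)=\rho^{m-2k}(1+\varepsilon\rho^2)$. Let $F\in W^{1,2}\cap L^N$ be a closed $k$-form such that*
$$\int_{\{\rho>\delta\}}\theta(\rho)\big(|F|^2+|\nabla F|^2\big)<\infty.$$
*Assume that almost everywhere on $\{\rho>\delta\}$,*
$$\theta(\rho)\,d^*F-\theta'(\rho)\,\iota_{d\rho}F=\kappa\,S(F).\tag{4.4}$$
*On this set define $M$ by (4.2), with $v=d\rho/\rho$ and $Z=\kappa S(F)/\theta(\rho)$. Then*
$$\int_{\{\rho>\delta\}}\Big(\rho^{m-1}+\rho^{m-3}|d\rho|^2+\frac{\rho^{m-2k-1}}{k(m-k)}|\nabla F-M|^2\Big)\le\kappa^2\int\rho^{m+1}.\tag{4.5}$$

*Proof.* Put $a=\rho\theta'/\theta$, so that $-1\le a_0\le a\le a_0+2$. By Lemma 2.2, $Z$ is orthogonal to every $\iota_jF$. Equation (4.4) says that $d^*F=Z+a\,\iota_vF$. Since $dF=0$ and $|F|=\rho^k$, the family $T_j=\nabla_jF$ is of type $a$ almost everywhere on $\{\rho>\delta\}$.

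Let $\chi:[0,\infty)\to[0,1]$ be smooth and nondecreasing, equal to $0$ near $[0,\delta]$ and to $1$ near infinity. We put
$$\eta(\rho)=\chi(\rho)\,\frac{\theta(\rho)}{\rho},\qquad G=\eta(\rho)F.$$

We first check that (2.1) holds for this $G$. Take a smooth compactly supported function $\psi$ equal to $1$ near $0$. The form $G_R=\psi(\rho/R)\,G$ is a smooth compactly supported function of $F$, so it belongs to $W^{1,2}$. Since $k|v||F|\le|\nabla F|$, the integrand of (2.1) for $G_R$ is bounded by
$$C\,\theta(\rho)\big(|F|^2+|\nabla F|^2\big)\,1_{\{\rho>\delta\}},$$
with $C$ independent of $R$. We let $R\to\infty$ by dominated convergence.

Now we compute that integrand. We have $d\eta=\big((a-1)\eta+\chi'\theta\big)v$. Therefore
$$\langle\nabla F,\nabla G\rangle=\eta|\nabla F|^2+k\big((a-1)\eta+\chi'\theta\big)|v|^2|F|^2,$$
$$\langle d^*F,d^*G\rangle=\eta|Z|^2+a\,(\eta-\chi'\theta)\,|\iota_vF|^2.$$
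Inserting Lemma 4.1 and using $l-1=m-k$, we turn (2.1) into
$$\begin{aligned}0=\int\Big\{&\eta\Big[|\nabla F-M|^2+k(m-k)|F|^2+k(k+a)|v|^2|F|^2\\&\qquad+(a-a_0)|\iota_vF|^2-\frac{m-k}l|Z|^2\Big]\\&+\chi'\theta\Big[k|v|^2|F|^2+a|\iota_vF|^2\Big]\Big\}.\end{aligned}$$

The last bracket is nonnegative, because $a\ge-1$ and $|\iota_vF|\le|v||F|$. Moreover, $a-a_0\ge0$, $k+a\ge m-k$ and $\eta\ge\chi\rho^{m-2k-1}$. For the only negative term, Lemma 2.2 gives
$$\eta\,\frac{m-k}l|Z|^2\le k(m-k)\,\kappa^2\,\frac{\rho^{2l-1}}{\theta}\le k(m-k)\,\kappa^2\rho^{m+1}.$$

Dividing by $k(m-k)$, we obtain (4.5) with an extra factor $\chi(\rho)$ on the left. We conclude by letting $\chi$ increase to the indicator function of $(\delta,\infty)$. ∎

## 5. The Regularized Problem

In this section we construct almost extremal forms to which Proposition 4.2 applies. Put
$$s=\frac{m+2}k=N+\frac1k .$$
Let $\mathcal M$ be the set of closed $k$-forms $F\in L^s$ with $L(F)=1$. It is nonempty, by Proposition 2.3 and because a reflection changes the sign of $w$. We set
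$$I=\inf_{F\in\mathcal M}\int\rho^m.$$

For $0<\delta\le1$ we write $\bar\rho=\max(\rho,\delta)$ and define
$$\theta_\delta(\rho)=\bar\rho^{\,m-2k}(1+\delta\bar\rho^{\,2}),\qquad\Phi_\delta(\tau)=\int_0^\tau\theta_\delta(t^{1/k})\,t\,dt.$$
Uniformly in $F$, we have
$$\Phi_\delta(|F|)=\frac1q\rho^m+\frac\delta s\rho^{m+2}+O(\delta^m),\qquad\theta_\delta(\rho)|F|^2=\rho^m+\delta\rho^{m+2}+O(\delta^m).\tag{5.1}$$

The gradient of $F\mapsto\Phi_\delta(|F|)$ is the locally Lipschitz map $P(F)=\theta_\delta(\rho)F$. Where $\rho\ne\delta$, the eigenvalues of its derivative are $\theta_\delta$ and $\theta_\delta+\rho\theta_\delta'/k\ge\theta_\delta/2$. For fixed $\delta$, both are comparable to $(1+|F|)^{s-2}$. Integrating along a segment, we get
$$\langle P(F)-P(G),F-G\rangle\ge c_\delta\,(1+|F|+|G|)^{s-2}|F-G|^2.\tag{5.2}$$

**Proposition 5.1.** *The functional $\int\Phi_\delta(|F|)$ has a minimizer $F_\delta$ on $\mathcal M$. There is a number $\kappa_\delta$ such that*
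$$\int\langle P(F_\delta),d\xi\rangle=\kappa_\delta\int\langle S(F_\delta),\xi\rangle\qquad\text{for all }\xi\in W^{1,s}.\tag{5.3}$$
*Moreover, with $\rho_\delta=|F_\delta|^{1/k}$, we have $\int\rho_\delta^m\to I$ and $\kappa_\delta\to I$ as $\delta\to0$.*

*Proof.* A minimizing sequence is bounded in $L^s$, so we may assume that it converges weakly. By fact i) and Rellich's theorem, the primitives converge strongly in $L^s$. By fact ii), the forms $S(F)$ converge weakly in $L^{s/(N-1)}$. Since $s>N$, the constraint $L=1$ passes to the limit. The functional is convex and continuous, so the limit $F_\delta$ is a minimizer.

The derivative of $L$ at $F_\delta$ is nonzero, by homogeneity. The Lagrange multiplier rule and (2.2) give (5.3). Taking for $\xi$ the primitive of $F_\delta$, we find
$$\kappa_\delta=\int\theta_\delta(\rho_\delta)|F_\delta|^2.\tag{5.4}$$

Comparing $F_\delta$ with an arbitrary fixed element of $\mathcal M$ and using (5.1), we see that
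$$\limsup_{\delta\to0}\int\Big(\frac1q\rho_\delta^m+\frac\delta s\rho_\delta^{m+2}\Big)\le\frac Iq.$$
On the other hand, $\int\rho_\delta^m\ge I$. Hence $\int\rho_\delta^m\to I$ and $\delta\int\rho_\delta^{m+2}\to0$. Now (5.1) and (5.4) give $\kappa_\delta\to I$. ∎

**Proposition 5.2.** *The form $F_\delta$ satisfies the hypotheses of Proposition 4.2 with $\varepsilon=\delta$ and $\kappa=\kappa_\delta$.*

*Proof.* Write $F=F_\delta=dA$ with $A\in W^{1,s}$. In this proof constants may depend on $\delta$ and on $F$.

Let $X$ be a Killing field, and let $F_t$ and $A_t$ be the pullbacks of $F$ and $A$ by its flow. Then $F_t$ also satisfies (5.3), and $\|A_t-A\|_s\le C|t|$. We subtract the two equations and take $\xi=A_t-A$.

Put $U=1+|F|+|F_t|$. Since $S$ is a polynomial map of degree $N-1$ and $N<s$, we have $|S(F_t)-S(F)|\le CU^{s-2}|F_t-F|$. Thus (5.2) gives
$$\int U^{s-2}|F_t-F|^2\le C\int U^{s-2}|F_t-F|\,|A_t-A|.$$
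By the inequalities of Cauchy–Schwarz and Hölder,
$$\int U^{s-2}|F_t-F|^2\le C\int U^{s-2}|A_t-A|^2\le C\|U\|_s^{s-2}\|A_t-A\|_s^2\le Ct^2.$$

As $U\ge1$ and $s>2$, the Lie derivative $\mathcal L_XF$ belongs to $L^2$. The difference quotients converge to it in $L^2$, and Fatou's lemma gives $\int(1+|F|)^{s-2}|\mathcal L_XF|^2<\infty$. The Killing fields span every tangent space, and $|\mathcal L_XF-\nabla_XF|\le C|F|$. Therefore $F\in W^{1,2}$ and
$$\int(1+|F|)^{s-2}\big(|F|^2+|\nabla F|^2\big)<\infty.$$
This is the required integrability.

Finally, $|\nabla P(F)|\le C(1+|F|)^{s-2}|\nabla F|$ is integrable, so $P(F)\in W^{1,1}$. By (5.3), $d^*P(F)=\kappa_\delta S(F)$ almost everywhere. On $\{\rho>\delta\}$ this is (4.4). ∎

## 6. The Sharp Inequality

### 6.1. The Best Constant

We can now prove the main result.

**Theorem 6.1.** *Let $k,N\ge2$ and $m=kN-1$. Inequality (1.1) holds for every closed $k$-form $F\in L^{m/k}(S^m)$, and its constant is the best possible.*

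*Proof.* By Propositions 5.2 and 4.2, the function $\bar\rho_\delta=\max(\rho_\delta,\delta)$ satisfies $\bar\rho_\delta^{\,(m-1)/2}\in W^{1,2}$ and
$$Q(\bar\rho_\delta)\le\kappa_\delta^2\int\bar\rho_\delta^{\,m+1}+\delta^{m-1}.$$
By Hölder's inequality and fact i),
$$1=L(F_\delta)\le C\|F_\delta\|_N^N\le C\int\bar\rho_\delta^{\,m+1},$$
with $C$ independent of $\delta$. Combining these two estimates with Proposition 3.1, we obtain
$$1\le\|\bar\rho_\delta\|_m^2\,\big(\kappa_\delta^2+C\delta^{m-1}\big).$$
As $\delta\to0$, Proposition 5.1 gives $1\le I^{2/m}I^2$. Hence $I\ge1$.

By homogeneity, $L(F)\le\|\rho\|_m^{m+1}$ for every closed $F\in L^s$. By density, the same holds for every closed $F\in L^q$. Replacing $W$ by $-W$ gives the bound for $-L(F)$, so (2.3) is proved. The constant is attained by Proposition 2.3. ∎

### 6.2. The Extremal Forms

**Theorem 6.2.** *A smooth closed form $F\not\equiv0$ gives equality in (1.1) if and only if $F=\Psi^*i^*\Omega$, where $\Omega$ is a maximal constant form and $\Psi$ is an orientation preserving conformal transformation of $S^m$.*

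*Proof.* These forms give equality, by Proposition 2.3 and conformal invariance.

For the converse, we rescale $F$ and, if necessary, change the sign of $W$, so that $L(F)=\int\rho^m=1$. By Theorem 6.1, $F$ minimizes $\int|F|^q$ on $\{L=1\}$. Since $q>1$, it is a weak solution of $d^*(\rho^{m-2k}F)=\kappa S(F)$. Testing with a primitive of $F$ shows that $\kappa=1$.

The equation holds classically where $F\ne0$. So Proposition 4.2 applies with $\varepsilon=0$ and every $\delta>0$. Letting $\delta\to0$, we find that $\rho^{(m-1)/2}\in W^{1,2}$ and
$$Q(\rho)+\frac1{k(m-k)}\int_{\{\rho>0\}}\rho^{m-2k-1}|\nabla F-M|^2\le\int\rho^{m+1}\le Q(\rho),\tag{6.1}$$
where the last step is (3.2). Thus equality holds in (3.2), and $\rho^2g=\Psi^*g$ by Proposition 3.1.

We replace $F$ by $(\Psi^{-1})^*F$, which is again extremal and has $\rho=1$. Now $v=0$ and $Z=d^*F$, and (6.1) gives
$$\nabla_jF=-\frac1l\,e^j\wedge d^*F.$$
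Hence $|\nabla F|^2=|d^*F|^2/l$. Formula (2.1) with $G=F$ then yields $\int|d^*F|^2=kl\int|F|^2$. By fact iv), $F=i^*\Omega$ for a constant form $\Omega$.

The mean of $|\iota_x\Omega|^2$ over $x\in S^m$ is $\frac k{m+1}|\Omega|^2=|\Omega|^2/N$. Since $|F|=1$, we get $|\Omega|^2=N/(N-1)$. By (2.2), equality in (1.1) now says that $|w(\Omega)|=\gamma|\Omega|^N$. ∎

### 6.3. Particular Cases

Let $\Omega_0=\sum_{j=0}^n dx_j\wedge dy_j$ be the standard symplectic form on $\mathbb C^{n+1}$.

**Corollary 6.3.** *For every $n\ge1$ and every smooth real $1$-form $A$ on $S^{2n+1}$,*
$$\Big|\int_{S^{2n+1}}A\wedge(dA)^n\Big|\le\Big(\frac\pi{\sqrt n}\Big)^{n+1}\Big(\frac1{|S^{2n+1}|}\int_{S^{2n+1}}|dA|^{\frac{2n+1}2}dV\Big)^{\frac{2n+2}{2n+1}}.$$
*Equality holds if and only if $dA=c\,\Psi^*i^*\Omega_0$, where $c\ge0$ and $\Psi$ is a conformal transformation of either orientation.*

*Proof.* Take $k=2$, $r=1$, $N=n+1$ and $W(F)=F^{n+1}$. After an orthogonal transformation, a constant $2$-form can be written as $\Omega=\sum\lambda_j\,dx_j\wedge dy_j$ with $\lambda_j\ge0$. Then
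$$|w(\Omega)|=N!\prod_j\lambda_j\le N!\,N^{-N/2}|\Omega|^N,$$
with equality exactly when all the $\lambda_j$ coincide. So $\gamma=N!\,N^{-N/2}$. Since $|B^{2N}|=\pi^N/N!$, the statement follows from Theorems 6.1 and 6.2. ∎

**Remark 6.4.** For $N=2$, $k$ even and $W(F)=F\wedge F$, we have $\gamma=1$, and (1.1) is the inequality of [WZ26b]. For $k=4$, $N=3$ and $W(F)=F^3$, it gives the best constant for the Chern–Simons term of [CJS78] on $S^{11}$, in terms of the maximum of a cubic polynomial on the unit sphere of $\Lambda^4\mathbb R^{12}$.

## 7. The Hopf Fibration

In this section we return to the question of [Z26]. Let $h:S^{2n+1}\to\mathbb{CP}^n$ be the Hopf fibration, and normalize the Fubini–Study form $\omega$ by $h^*\omega=i^*\Omega_0$. We take $W(F)=F^{n+1}$, so that $|h^*\omega|=\sqrt n$ and $\mathrm{CS}(h^*\omega)=\pi^{n+1}$. All maps are smooth.

### 7.1. The Energy $\mathcal E_1$

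For odd $n$ the next theorem is contained in [WZ26b, Z26]. The final step of its proof, the descent to $\mathbb{CP}^n$, is the same as there.

**Theorem 7.1.** *Let $n\ge1$, and let $u:S^{2n+1}\to\mathbb{CP}^n$ be homotopic to $h$. Then $\mathcal E_1(u)\ge\mathcal E_1(h)$. Equality holds if and only if $u=\sigma\circ h\circ\Psi$, where $\sigma$ is a symplectic diffeomorphism of $\mathbb{CP}^n$ and $\Psi$ is an orientation preserving conformal transformation.*

*Proof.* Lifting the homotopy, we can write $u=h\circ\tilde u$, where $\tilde u:S^{2n+1}\to S^{2n+1}$ has degree one. Hence $\mathrm{CS}(u^*\omega)=\pi^{n+1}$, and Corollary 6.3 gives the inequality.

If equality holds, then $u^*\omega=c\,\Psi^*h^*\omega$. The value of CS forces $c=1$ and shows that $\Psi$ preserves orientation. So $u_1=u\circ\Psi^{-1}$ satisfies $u_1^*\omega=h^*\omega$. This form has rank $2n$, and its kernel is tangent to the Hopf circles. Therefore $u_1$ is a submersion that is constant on those circles.

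It follows that $u_1=\sigma\circ h$ with $\sigma^*\omega=\omega$. The map $\sigma$ is a local diffeomorphism of a compact simply connected manifold to itself, hence a diffeomorphism. The converse follows from conformal invariance. ∎

### 7.2. The Energy $\mathcal E_n$

For $p=n$ the answer is the opposite one. The construction adapts the idea of thick tubes from the theory of $k$-dilation, see Guth [Gu13].

**Theorem 7.2.** *If $n\ge2$, the infimum of $\mathcal E_n$ in the homotopy class of $h$ is zero.*

*Proof.* Write the points of $S^{2n+1}$ as $(z_0,z')$, with $z'=(z_1,y)$ and $y\in\mathbb C^{n-1}$. Since $\mathrm{SU}(n)$ is simply connected, there is a smooth map $\Lambda:[0,1]\times S^1\to\mathrm{SU}(n)$ such that
$$\Lambda(t,\zeta)=\operatorname{diag}(\zeta^{1-n},\zeta,\dots,\zeta)\ \text{ for }t\le\tfrac12,\qquad\Lambda(t,\zeta)=\mathrm{Id}\ \text{ for }t\ge\tfrac34.$$
Take a smooth function $\beta\ge0$ with $\beta(0)=1$ and $\beta=0$ on $[\frac14,1]$, and define
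$$u_0(z)=\Big[\beta(|z'|^2)\,z_0\ :\ \Lambda\big(|z'|^2,z_0/|z_0|\big)z'\Big].$$
This map is smooth. To see that it is homotopic to $h$, first deform $\beta$ linearly to $1$, and then replace $\Lambda(t,\cdot)$ by $\Lambda(t+\tau(1-t),\cdot)$ for $0\le\tau\le1$.

Where $|z'|^2>\frac14$, the map $u_0$ takes values in a hyperplane, so $u_0^*\omega^n=0$. Where $|z'|^2<\frac12$, it is invariant under
$$(z_0,z_1,y)\mapsto(e^{it}z_0,e^{int}z_1,y).$$
The generator $X$ of this action does not vanish there. Hence in that region the $2n$-form $u_0^*\omega^n$ is a multiple of the contraction of $dV$ with $X$.

The open set $\{|y|<1\}$, with the metric $g/(1-|y|^2)$, is the Riemannian product of $S^3$ and the real hyperbolic space $\mathbb H^{2n-2}$. Here $y$ is a coordinate on the second factor, and $X$ is tangent to the first. Therefore
$$u_0^*\omega^n=\alpha_y\wedge dV_{\mathbb H},$$
where $\alpha_y$ is a $2$-form on $S^3$ that vanishes for $y$ outside a compact set $K\subset\mathbb H^{2n-2}$.

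Given $T>1$, choose a diffeomorphism $\psi$ of $\mathbb H^{2n-2}$ that comes from a compactly supported flow and has Jacobian $J_\psi\ge T$ on $K$. For example, we may cut off the flow of dilations in geodesic normal coordinates. Then $\mathrm{id}\times\psi$ extends to a diffeomorphism of the sphere that is isotopic to the identity. So $u=u_0\circ(\mathrm{id}\times\psi)^{-1}$ is homotopic to $h$.

Computing the conformally invariant energy in the product metric, we obtain
$$\mathcal E_n(u)=\int_{S^3\times K}|\alpha_y|^{\frac{2n+1}{2n}}J_\psi(y)^{-\frac1{2n}}\,dV_{S^3}\,dV_{\mathbb H}\le T^{-\frac1{2n}}\,\mathcal E_n(u_0).$$
Letting $T\to\infty$ completes the proof. ∎
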